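\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathsf C}
\newcommand{\RR}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sq}[1]{\|#1\|_{\mathrm{sq}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

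\title[Gibbs dynamics for the full von K\'arm\'an system]
{Invariant Gibbs dynamics for the full von K\'arm\'an system with in-plane inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a global flow preserving the Gibbs measure for the full von K\'arm\'an system on the two-dimensional torus, and show that it is the limit of the Galerkin approximations. Because of the in-plane inertia, the equilibrium stress is as rough as white noise, and no nonlinear smoothing is expected. The proof has two main steps. (i) By a normal form ordered in frequency, whose commutators are estimated as random operators, we show that the linearized flow with cutoff $N$ grows at a rate $O(\log N)$. (ii) We compare two cutoffs through their Poisson brackets, which requires no expansion of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

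\subsection{Elastic plates in thermal equilibrium}

We consider a thin elastic plate over $\T^2=(\R/2\pi\Z)^2$, with transverse displacement $h(x,t)\in\R$ and in-plane displacement $U(x,t)\in\R^2$. Our goal is to construct the equilibrium dynamics of the full von K\'arm\'an system, formally given by
\begin{equation}\label{VK}
\begin{cases}
\dt^2h+\Delta^2h=\Div(\sigma\nb h),\\
\dt^2U=\Div\sigma,
\end{cases}
\qquad
\sigma=\CC\big(\eps(U)+\tfrac12\nb h\otimes\nb h-\infty\cdot\mathrm{Id}\big).
\end{equation}
Here $\eps(U)=\frac12(\nb U+\nb U^T)$. The elasticity tensor $\CC$ is any symmetric positive definite map on symmetric $2\times2$ matrices; it need not be small or isotropic. We write $|e|_\CC^2=\CC e:\bar e$.

The state is $u=(h,p,U,v)$ with $p=\dt h$ and $v=\dt U$, and all components have mean zero. We fix $\kappa>0$ and work in
\[
\HH=H^{1-\kappa}\times H^{-1-\kappa}\times H^{-\kappa}\times H^{-1-\kappa},
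\]
which lies $1+\kappa$ derivatives below the energy space. Let $\pi_N$ be the projection onto the frequencies $|n|\le N$. Let $E_N$ be the space of states for which $h,p$ have frequencies at most $N$ and $U,v$ have frequencies at most $2N$. Set
\[
q_N(h)=\tfrac12\big(\nb\pi_Nh\otimes\nb\pi_Nh-c_N\mathrm{Id}\big),
\qquad c_N=\tfrac12\sum_{0<|n|\le N}|n|^{-2}\sim\log N,
\]
and, with the normalized Lebesgue measure on $\T^2$,
\begin{equation}\label{Ham}
H_N(u)=\frac12\int_{\T^2}p^2+|\Delta h|^2+|v|^2+|\eps(U)+q_N(h)|_\CC^2\,dx.
\end{equation}
Hamilton's equations on $E_N$ are the Galerkin system
\begin{equation}\label{VKN}
\dt^2h+\Delta^2h=\pi_N\Div(\sigma\nb h),\qquad
\dt^2U=\Div\sigma,\qquad
\sigma=\CC(\eps(U)+q_N(h)).
\end{equation}
Its flow $\Phi_t^N$ is global and preserves the Gibbs probability measure $d\mu_N\propto e^{-H_N}du$. Under the limit of these measures, $q_N(h)$ converges to a distribution $q(h)$; see Section \ref{SEC:Gibbs}.

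The following is the main result of this paper.

\begin{theorem}\label{THM:main}
The measures $\mu_N$ converge weakly on $\HH$ to a probability measure $\mu$. There is a measurable map $u\mapsto(\Phi_tu)_{t\in\R}$ from $\HH$ to $C(\R;\HH)$ with the following properties.

\smallskip\noindent
\textup{(i)} Let $u_N$ be any random initial data with law $\mu_N$ which converge in probability in $\HH$ to some $u$. Then $\Phi_t^Nu_N$ converges in probability to $\Phi_tu$ in $C(I;\HH)$ for every compact interval $I$.

\smallskip\noindent
\textup{(ii)} Each $\Phi_t$ preserves $\mu$. For all $s,t\in\R$, we have $\Phi_0=\mathrm{Id}$ and $\Phi_{t+s}=\Phi_t\circ\Phi_s$, $\mu$-almost surely.

\smallskip\noindent
\textup{(iii)} Let $u$ have law $\mu$, let $(h,p,U,v)(t)=\Phi_tu$, and let $\sigma=\CC(\eps(U)+q(h))$. Then $\dt h=p$, $\dt U=v$, $\dt v=\Div\sigma$, and
\[
\dt p+\Delta^2h=\lim_{R\to\infty}\Div(\sigma\nb\pi_Rh).
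\]
The limit holds in probability against each test function $\phi(t)e^{in\cdot x}$ with $\phi\in C_c^\infty(\R)$.
\end{theorem}

The constant $c_N$ is the only renormalization. Subtracting it amounts to adding the uniform contraction $-\frac12c_Nx$ to $U$. It expresses the shrinking of the projected area of a thermally wrinkled sheet.

The energy \eqref{Ham} is the standard model of a crystalline membrane at positive temperature, going back to Nelson and Peliti \cite{NP}. Its bending and sound waves are the flexural and in-plane phonons of graphene \cite{MO}, and vibrating plates are a basic example in wave turbulence \cite{DJR}. The Cauchy problem for the full system, and for its variants with rotational inertia or curvature, has been studied for data of finite energy or better. See Sedenko \cite{Sed}, Puel--Tucsnak \cite{PT}, Lasiecka \cite{Las}, Koch--Lasiecka \cite{KL}, and the monograph \cite{CL} for background. We know of no well-posedness result for \eqref{VK} below the energy space, for deterministic or for random data. In particular, to our knowledge it was open whether the equilibrium dynamics has a limit as the cutoff is removed.

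The study of invariant Gibbs measures for dispersive equations was developed by Bourgain \cite{Bo94,Bo96}. It now covers the defocusing nonlinear Schr\"odinger equations on $\T^2$ \cite{DNY1} and the cubic wave equation on $\T^3$ \cite{BDNY}. The results closest to ours concern a Schr\"odinger field coupled to a wave. Bourgain \cite{BoZ} treated the Zakharov system in one dimension. Seong \cite{Seong} treated the Zakharov--Yukawa system on $\T^2$, in which the potential has regularity just below $-\gamma$, for $\gamma<\frac13$. In this scale, \eqref{VK} corresponds to $\gamma=1$.

\begin{remark}
Property (i) determines $\Phi$ up to $\mu$-null sets, and this is the sense in which the dynamics is unique. We do not prove uniqueness among all distributional solutions.
\end{remark}

\subsection{The lack of nonlinear smoothing}

This subsection is heuristic, except for the notation. Let $\RR=\nb|\nb|^{-1}$ and
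\[
\psi^\pm=|\nb|h\pm i|\nb|^{-1}p,\qquad\text{so that}\qquad\nb h=\tfrac12\RR(\psi^++\psi^-).
\]
Then $\psi^+$ behaves like a Gaussian free field, and the plate equation becomes
\[
(i\dt+\Delta)\psi^+=\RR^*\big(\sigma\,\RR\operatorname{Re}\psi^+\big).
\]
If $\dt^2U$ is dropped from \eqref{VK}, one obtains the reduced F\"oppl--von K\'arm\'an equation. There $\sigma$ is a quadratic function of $h$ with regularity just below $0$, like the potential in the cubic equation of \cite{Bo96}. In the full system the sound waves carry thermal energy, and $\sigma$ contains a spatial white noise. It is thus one derivative rougher.

If $c$ is a sound speed, the $n$-th Fourier coefficient of the second Picard iterate has variance comparable to
\[
\sum_m|m|^{-2}\min\Big(t,\ \big||n|^2-|m|^2\pm c|n-m|\big|^{-1}\Big)^2.
\]
On average over large $n$ this is $t|n|^{-2}$, which is the size of the linear solution. The problem is therefore critical for the probabilistic scaling of \cite{DNY1}. The decompositions into explicit terms and a smoother remainder in \cite{Bo96,DPD,DNY2} all need a positive gain at this step.

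\subsection{An approach through the linearized flow}

We make no attempt to describe the solution. Instead, we measure tangent vectors in the space
\[
Z=\dot H^1\times\dot H^{-1}\times\dot H^{\frac12}\times\dot H^{-\frac12},
\]
which the symplectic form identifies with its dual. Throughout the paper,
\[
\ld=\log N,
\]
and $O(\ld^{-\infty})$ means $O(\ld^{-a})$ for every $a>0$.

\begin{theorem}\label{THM:lin}
There is $C_*>0$ such that, for $u$ outside a set of $\mu_N$-measure $O(\ld^{-\infty})$,
\[
\|D\Phi_t^N(u)\|_{Z\to Z}\les N^{C_*|t|},\qquad|t|\le1.
\]
\end{theorem}

The potential in the linearized equation has size about $N$, so Gronwall's inequality gives nothing comparable. The scattering responsible for the lack of smoothing is, however, skew-adjoint, and it can be left in the equation. We remove the non-resonant interactions by a normal form \cite{Shatah}, one dyadic scale at a time and starting from the top. For the white noise potential, this is a time-dependent relative of the change of unknown used for the Anderson Hamiltonian in \cite{AC,GUZ}.

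The resulting commutators have no deterministic smoothing. We estimate them as random operators, with a gain from the multilinear phase. For this technique see Gubinelli--Koch--Oh \cite{GKO}, as well as \cite{Bo96,DNY2}. Here only one logarithm can be lost. The sum over scales costs one and the matrix concentration inequality costs another, and Lemma \ref{LEM:sq} shows that these two losses add instead of multiplying.

A logarithmic growth rate is what the argument of Yudovich \cite{Yud} requires; see \cite{Sed} for its use for plates. That argument does not apply directly, since the solutions with cutoffs $N$ and $2N$ are not close in $Z$. We argue by duality, as in \cite{DL,AF}, and use the classical Kubo--Martin--Schwinger identity \cite{GV,AS}
\begin{equation}\label{KMS}
\int G\,\{F,H_N\}\,d\mu_N=\int\{F,G\}\,d\mu_N.
\end{equation}
This identity is an integration by parts along the divergence-free vector field $\{F,\cdot\}$. Its right-hand side sees the nonlinearity only through the measure. We find coordinates in which two cutoffs have almost the same measure and almost the same bracket, and obtain the following comparison.

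\begin{theorem}\label{THM:comp}
There is $T>0$ with the following property. For $N\le M\le2N$, there is a map $\mathcal P_{N,M}:E_M\to E_N$ such that the image of $\mu_M$ is within $O(N^{-1/4})$ of $\mu_N$ in total variation and, for every $a>0$,
\[
\mu_M\Big(\sup_{|t|\le T}\|\Phi_t^Mu-\Phi_t^N\mathcal P_{N,M}u\|_\HH>\ld^{-a}\Big)=O(\ld^{-\infty}).
\]
The map $\mathcal P_{N,M}$ shifts each $\ft U(k)$ with $|k|>\sqrt N$ by a polynomial in $h$ and then projects onto $E_N$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(i), (ii)}]
For dyadic $N$, couple $\mu_N$ and $\mu_{2N}$ so that $u_N=\mathcal P_{N,2N}u_{2N}$ except with probability $O(N^{-1/4})$. Glue these couplings and set $X_N(t)=\Phi_t^Nu_N$. By Theorem \ref{THM:comp} and the Borel--Cantelli lemma, $X_N$ converges almost surely in $C([-T,T];\HH)$ to some $X$, and for every $a>0$
\begin{equation}\label{rate}
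\mathbb P\big(\|X_N-X\|_{C([-T,T];\HH)}>\ld^{-a}\big)=O(\ld^{-\infty}).
\end{equation}

Almost surely, $u_N=\mathcal P_{N,2N}u_{2N}$ for all large $N$. For such $N$, the components $h,p,v$ of $u_N$ are Fourier projections of those of $X(0)$. Each coefficient $\ft U(k)$ of $u_N$ differs from that of $X(0)$ by finitely many shifts, which are polynomials in $h$. Hence, for all large $N$, $u_N$ agrees with a fixed measurable function of $X(0)$. It follows that $X(t)=\Phi_t(X(0))$ on $[-T,T]$ for a measurable map $\Phi$. Let $\mu$ be the law of $X(0)$. Comparing a general $M$ with a dyadic $N$, we see that the whole sequence of stationary Galerkin solutions converges in law to $X$ on $[-T,T]$. In particular, $\mu_N\to\mu$.

By stationarity, these solutions are tight in $C(\R;\HH)$. Any limit point $Y$ is stationary and satisfies $Y(jT+t)=\Phi_t(Y(jT))$ for $|t|\le T$ and $j\in\Z$. Extending $\Phi$ by concatenation, we get $Y=\Phi(Y(0))$. The limit point is therefore unique, and its stationarity gives (ii).

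Finally, let $u_N\to u$ be as in (i). By Lusin's theorem, $\Phi$ can be approximated in $\mu$-measure by a continuous map $\Psi:\HH\to C(I;\HH)$. The convergence in law gives
\[
\E\big[1\wedge\|\Phi^Nu_N-\Psi u_N\|\big]\to\E\big[1\wedge\|\Phi u-\Psi u\|\big],
\]
and the right-hand side can be made arbitrarily small. Since $\Psi u_N\to\Psi u$ in probability, (i) follows.
\end{proof}

Theorems \ref{THM:lin} and \ref{THM:comp} are proved in Sections \ref{SEC:lin} and \ref{SEC:comp}. Part (iii) of Theorem \ref{THM:main} is proved in Section \ref{SEC:eq}.

\section{Notations and basic lemmas}

\subsection{Conventions}

We assume that $N$ is large. The letters $K,L$ denote dyadic numbers, and $P_K=\pi_K-\pi_{K/2}$ with $P_1=\pi_1$. Norms without a subscript are $L^2$-norms or the associated operator norms. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$.

We fix a large absolute constant $A$. Implicit constants may depend on $A$ and $\CC$, but exponents denoted by $C$ do not depend on $A$. An event is \emph{negligible} if its probability is $O(N^{C-A})$. A union of $N^C$ negligible events is negligible.

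\subsection{Gaussian estimates}

By hypercontractivity \cite{Simon}, a polynomial $X$ of degree $d$ in Gaussian variables satisfies
\begin{equation}\label{hyp}
\mathbb P\big(|X|>s\|X\|_{L^2(\mathbb P)}\big)\les e^{-cs^{2/d}}.
\end{equation}

Let $M_a$ be matrices with row index $n$ and column index $m$. We denote by $\|M\|_{m\to na}$ the norm of the array $M_a(n,m)$ as an operator from $\ell^2_m$ to $\ell^2_{n,a}$, and similarly for other groupings of indices. Thus
\[
\|M\|_{m\to na}^2=\Big\|\sum_aM_a^*M_a\Big\|,\qquad\|M\|_{ma\to n}^2=\Big\|\sum_aM_aM_a^*\Big\|.
\]

\begin{lemma}\label{LEM:NCK}
Suppose that all indices take at most $N^C$ values. Let $(g_a)$ and $(g'_b)$ be jointly Gaussian families, each consisting of independent standard real Gaussians. Outside a negligible event,
\begin{align}
\Big\|\sum_ag_aM_a\Big\|&\les\ld^{\frac12}\big(\|M\|_{m\to na}+\|M\|_{ma\to n}\big),\label{K1}\\
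\Big\|\sum_{a,b}\big(g_ag'_b-\E[g_ag'_b]\big)M_{ab}\Big\|
&\les\ld\big(\|M\|_{m\to nab}+\|M\|_{mab\to n}+\|M\|_{ma\to nb}+\|M\|_{mb\to na}\big).\label{K2}
\end{align}
\end{lemma}

\begin{proof}
For $r\ge\ld$, the Schatten $r$-norm is comparable to the operator norm. The non-commutative Khintchine inequality (\cite{LP}, \cite[Section 9.8]{Pisier}) therefore bounds the $L^r(\mathbb P)$-norm of the left-hand side of \eqref{K1} by $O(r^{1/2})$ times the bracket on the right.

For \eqref{K2}, let $(\wt g,\wt g')$ be an independent copy of $(g,g')$. By Jensen's inequality, when estimating the $L^r(\mathbb P)$-norm we may replace $g_ag_b'-\E[g_ag_b']$ by
\[
g_ag'_b-\wt g_a\wt g'_b=\tfrac12(g_a+\wt g_a)(g'_b-\wt g'_b)+\tfrac12(g_a-\wt g_a)(g'_b+\wt g'_b).
\]
In each product the two families are independent. Two applications of the Khintchine inequality, as in \cite{HP}, give the factor $O(r)$ and the four norms in \eqref{K2}. We conclude by Markov's inequality with $r=A\ld$.
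\end{proof}

\subsection{Random convolution matrices}

We call a centered complex Gaussian family $(g_l)$ \emph{white} if its variances are bounded and the pairs $(g_l,g_{-l})$ are independent for distinct $\pm l$. Separating real and imaginary parts and two half-lattices, we can write it as a sum of four families of independent real Gaussians, up to bounded coefficients. In the next two proofs we may therefore assume that the $g_l$ are independent, real and standard. All frequencies are $O(N)$.

\begin{lemma}\label{LEM:quad}
Let $g,g'$ be jointly Gaussian white families, and let
\[
X(n,m)=\sum_{l_1+l_2=n-m}b(n,m,l_1,l_2)\big(g_{l_1}g'_{l_2}-\E[g_{l_1}g'_{l_2}]\big).
\]
Suppose that $\sum_{l_1,l_2}|b|^2\le\beta^2$ whenever one of $n$, $m$, $m+l_1$, $m+l_2$ is held fixed. Then $\|X\|\les\ld\beta$ outside a negligible event.
\end{lemma}

\begin{proof}
Each of the four operators in \eqref{K2} is block diagonal with respect to one of the four listed quantities. Each block has Hilbert--Schmidt norm at most $\beta$.
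\end{proof}

For a family of operators $X_K$ indexed by dyadic $K\les N$, define
\[
\sq{X_K}=\Big\|\sum_KX_K^*X_K\Big\|^{\frac12}+\Big\|\sum_KX_KX_K^*\Big\|^{\frac12}.
\]
This is a norm on such families. A matrix has \emph{scale $K$} if it is supported on $K/2<\max(|n|,|m|)\le K$. We have
\begin{equation}\label{sq1}
\Big\|\sum_KX_KX_K'\Big\|\le\sq{X_K}\sq{X_K'},
\qquad
\Big\|\sum_KX_K\Big\|\le2\sq{X_K}\ \text{ if each $X_K$ has scale $K$}.
\end{equation}
The first bound is the Cauchy--Schwarz inequality. The second follows from $X_K=P_KX_K+X_KP_K-P_KX_KP_K$.

A deterministic matrix $b$ of scale $K$ is \emph{admissible} if
\begin{equation}\label{ad1}
\sup_n\sum_m\big(|b(n,m)|^2+|b(m,n)|^2\big)\les1
\end{equation}
and, for $1\le L\le K/8$,
\begin{equation}\label{ad2}
\sup_n\sum_{|m|\le L}\big(|b(n,m)|^2+|b(m,n)|^2+|b(n+m,m)|^2+|b(m,n+m)|^2\big)\les\frac LK.
\end{equation}
For example, $b$ is admissible if $|b|\les K^{-1}$.

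\begin{lemma}\label{LEM:sq}
Let $X_K(n,m)=b_K(n,m)g_{n-m}$, where $g$ is white and $b_K$ is admissible of scale $K$, uniformly in $K$. Then $\sq{X_K}\les\ld^{1/2}$ outside a negligible event.
\end{lemma}

\begin{proof}
By \eqref{K1} and \eqref{ad1}, $\|X_K\|\les\ld^{1/2}$. Let $L\le K/8$ and write $X_K\pi_L=\sum_ag_aM_a$, where $M_a$ is supported on the diagonal $n-m=a$. By admissibility,
\[
\Big\|\sum_aM_a^*M_a\Big\|\les1,\qquad
\Big\|\sum_aM_aM_a^*\Big\|\les\frac LK,\qquad
\Big\|\sum_ax_aM_a\Big\|_{\mathrm{HS}}^2\les\frac LK\sum_a|x_a|^2.
\]
The mean of $(X_K\pi_L)^*X_K\pi_L$ has norm $O(1)$. To its fluctuation we apply \eqref{K2} with $M_{ab}=M_a^*M_b$. The first two norms in \eqref{K2} are at most
\[
\Big\|\sum_aM_a^*M_a\Big\|^{\frac12}\Big\|\sum_aM_aM_a^*\Big\|^{\frac12}\les(L/K)^{\frac12}.
\]
The norm of the block matrix $(M_a^*M_b)_{a,b}$ equals $\|\sum_aM_aM_a^*\|\les L/K$. The bilinear form of the remaining operator is
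\[
\sum_{n,m,m'}\Big(\sum_bx_{b,m}M_b(n,m')\Big)\Big(\sum_ay_{a,m'}\overline{M_a(n,m)}\Big).
\]
By the Cauchy--Schwarz inequality and the Hilbert--Schmidt bound, it is $O(L/K)\|x\|\|y\|$. Hence, outside a negligible event,
\[
\|X_K\pi_L\|^2\les1+\ld(L/K)^{\frac12}\qquad\text{for all }L\le K.
\]
We use this once for all frequencies below $K/\ld^2$ together, and once for each higher dyadic block. This gives
\[
\|X_Kw\|\les\|w\|+\ld^{\frac12}\sum_{L\le K}(L/K)^{\frac14}\|P_Lw\|.
\]
There are $O(\ld)$ scales, so Young's inequality yields $\sum_K\|X_Kw\|^2\les\ld\|w\|^2$. The adjoints satisfy the same hypotheses.
\end{proof}

\section{On the Gibbs measure}\label{SEC:Gibbs}

For $k\ne0$, let $\Pi_k$ be the projection onto $\{k\odot a\}_a$ which is orthogonal for $|\cdot|_\CC$, and let $\Pi_0=0$. The Fourier multiplier $\Pi$ projects onto symmetric gradients. With $\Pi^\perp=1-\Pi$, we write
\begin{equation}\label{xi}
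e=\eps(U),\qquad\xi=e+\Pi q_N,\qquad\text{so that}\qquad\sigma=\CC(\xi+\Pi^\perp q_N).
\end{equation}
Then
\[
H_N=\frac12\int p^2+|\Delta h|^2+|v|^2+|\xi|_\CC^2\,dx+V_N(h),\qquad V_N=\frac12\int|\Pi^\perp q_N|_\CC^2\,dx.
\]
The change of variables $e\mapsto\xi$ preserves volume. Hence $d\mu_N\propto e^{-V_N}d\gamma_N$, where under $\gamma_N$ the fields $h,p,\xi,v$ are independent and Gaussian. The components of $|l|^2\ft h(l)$, $\ft p(l)$, $\ft\xi(l)$, $\ft v(l)$ and $|l|\ft\psi^\pm(l)$ are white. In this section, $\E$ is the Gaussian expectation.

The field $q_N$ lies in the second Wiener chaos. For $M\ge N\ge0$, with $q_0=0$,
\begin{equation}\label{qvar}
\E|\ft q_M(k)-\ft q_N(k)|^2\les\sum_{\substack{n+m=k\\\max(|n|,|m|)>N}}\frac1{|n|^2|m|^2}\les\frac{\log(2+|k|)}{(1+N+|k|)^2}.
\end{equation}
In particular, $q_N$ converges to a limit $q$ in $H^{-2}$, in mean square and at the rate $N^{-1}$.

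\begin{lemma}\label{LEM:Gibbs}
For every $r<\infty$, the densities $d\mu_N/d\gamma_N$, which depend only on $h$, converge in $L^r$ of the Gaussian measure. Moreover, $\|\Pi^\perp q_N\|\les\ld^{1/2}$ outside a $\mu_N$-negligible set.
\end{lemma}

\begin{proof}
The range of $\Pi_k$ is the kernel of the functional $e\mapsto ek^\perp\cdot k^\perp$. For $k=n+m\ne0$, this gives
\[
|\Pi_k^\perp(n\odot m)|\les|k|^{-2}|n\cdot k^\perp||m\cdot k^\perp|\le\min(|n|,|m|)^2,
\]
because $n\cdot k^\perp=-m\cdot k^\perp$. The final bound is trivial for $k=0$. With $g_n=|n|^2\ft h(n)$, we therefore have
\begin{equation}\label{null}
\ft{\Pi^\perp q_N}(k)=\sum_{\substack{n+m=k\\|n|,|m|\le N}}a(n,m)\big(g_ng_m-\E[g_ng_m]\big),\qquad|a(n,m)|\les\max(|n|,|m|)^{-2}.
\end{equation}
Thus $\E|\ft{\Pi^\perp q_N}(k)|^2\les\jb k^{-2}$ and $\E V_N\les\log N$.

Set $V_N^\circ=V_N-\E V_N$. By Wick's theorem, $V_M^\circ-V_N^\circ$ has components in the fourth and second chaoses only. The fourth has variance $\les\sum_k\jb k^{-2}(N+|k|)^{-2}$. The second is $\sum_n\alpha_n(|g_n|^2-1)$ with $|\alpha_n|\les(N+|n|)^{-2}$. Hence
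\begin{equation}\label{Vvar}
\E|V_M^\circ-V_N^\circ|^2\les N^{-2}\log N,\qquad M\ge N\ge2.
\end{equation}

We now apply Nelson's argument \cite{Simon}. We have $V_R^\circ\ge-C\log R$. Given large $s$, choose $R$ with $C\log R=s-1$. The event $\{V_N^\circ<-s\}$ is empty if $N\le R$. Otherwise it implies $|V_N^\circ-V_R^\circ|>1$, which has probability $O(e^{-cR^{1/4}})$ by \eqref{hyp} and \eqref{Vvar}. So $e^{-V_N^\circ}$ is bounded, and hence converges, in every $L^r$. Its mean is at least $1$ by Jensen's inequality. This proves the first claim. It also gives $\mu_N(V_N^\circ>A\ld)\le N^{-A}$, which proves the second.
\end{proof}

Under $\mu$, the field $h$ therefore has a density with respect to the Gaussian measure, and $\eps(U)=\xi-\Pi q(h)$ with $\xi$ an independent white noise on the range of $\Pi$.

The Gaussian estimates above can be applied with $2A$ in place of $A$. By Lemma \ref{LEM:Gibbs} and the Cauchy--Schwarz inequality, they then hold outside $\mu_N$-negligible sets. Moment bounds for polynomials transfer to $\mu_N$ in the same way. We use this without further comment.

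\section{On the random operators}\label{SEC:op}

\subsection{The linearized system}

Along a solution of \eqref{VKN}, we have
\begin{equation}\label{bg}
\dt e=\eps(v),\qquad\dt\psi^\pm=\mp i|\nb|^2\psi^\pm\pm if,\qquad f=|\nb|^{-1}\pi_N\Div(\sigma\nb h).
\end{equation}
For a complexified tangent vector $(h',p',U',v')$, set $z=(w^+,w^-,\nu)$, where
\[
w^\pm=|\nb|h'\pm i|\nb|^{-1}p',\qquad\nu=(\nu_1,\nu_2)=|\nb|^{-\frac12}(\eps(U'),v').
\]
We measure $\nu_1$ with $|\cdot|_\CC$. Then $\|z\|$ is equivalent to the $Z$-norm, and $\nb h'=\frac12\RR(w^++w^-)$. For a vector field $F$, let $\mathcal JF=(-i\pi_N\RR^*F,\,i\pi_N\RR^*F,\,0)$. The linearization of \eqref{VKN} is
\begin{equation}\label{lin}
\dt z=(-i\omega+\mathcal A+W+B+\mathcal D)z,
\end{equation}
where
\begin{align*}
\omega z&=(|\nb|^2w^+,\,-|\nb|^2w^-,\,0),\\
\mathcal Az&=\big(0,0,(\eps(\nu_2),\Div\CC\nu_1)\big),\\
Wz&=\mathcal J\big((\CC e)\nb h'\big),\\
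Bz&=\mathcal J\big((\CC|\nb|^{\frac12}\nu_1)\nb h\big)+\big(0,0,(0,|\nb|^{-\frac12}\Div\CC(\nb h\odot\nb h'))\big),\\
\mathcal Dz&=\mathcal J\big((\CC q_N)\nb h'+\CC(\nb h\odot\nb h')\nb h\big).
\end{align*}
The operator $\mathcal A$ is a skew-adjoint multiplier of order one. The blocks of $W$ mapping $w^\pm$ to $w^\pm$ are $\mp\frac i2\pi_N\RR^*(\CC e)\RR$, and they are also skew-adjoint.

We index matrix entries by $\alpha=(n,\iota)$ and $\beta=(m,\iota')$, where $\iota,\iota'\in\{+,-,0\}$ select $w^+$, $w^-$ or $\nu$. Thus $\omega_\alpha=\iota|n|^2$. The finitely many vector components are suppressed. An entry of $W$ has the form $O(1)\ft e(n-m)$. In an entry of $B$, exactly one index is of type $0$; call its frequency $k$ and the other frequency $j$. Such an entry is a sum of two terms
\[
O(|k|^{\frac12})\,\ft\psi^\pm(l),\qquad l=n-m\neq0,
\]
to which we attach the phases $\Omega=\omega_\alpha-\omega_\beta\mp|l|^2$.

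\subsection{Resonant and non-resonant parts}

Fix dyadic numbers
\[
K_0\sim\ld^{\frac9{10}},\qquad K_1\sim\ld^{\frac32},\qquad K_2\sim\ld^4.
\]
We decompose
\begin{equation}\label{dec}
W=\pi_{K_0}W\pi_{K_0}+\sum_{K>K_0}(W_K^0+W_K),\qquad
B=\pi_{K_1}B\pi_{K_1}+\sum_{K>K_1}(B_K^0+B_K).
\end{equation}
Here the terms indexed by $K$ have scale $K$. The part $W_K^0$ consists of the entries with $|\omega_\alpha-\omega_\beta|\le K^2/10$, and $B_K^0$ consists of the terms with $|\Omega|\le\ld K$. The condition defining $W_K^0$ is symmetric in $\alpha,\beta$, and it forces $\iota=\iota'$ and $|n|,|m|>K/4$. Therefore
\begin{equation}\label{skew}
W_K^0\text{ is skew-adjoint and supported on }K/4<|n|,|m|\le K.
\end{equation}

Set $B_K=B_K^0=0$ for $K\le K_1$. For $K>K_0$, let $S_K^W[e]$ be obtained from $W_K$ by dividing each entry by $i(\omega_\alpha-\omega_\beta)$. Let $S_K^B[\psi^+,\psi^-]$ be obtained from $B_K$ by dividing each term by $i\Omega$. Both are linear in their arguments. Put
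\[
Y_K=W_K+B_K,\qquad S_K=S_K^W[e]+S_K^B[\psi^+,\psi^-],\qquad S_K'=S_K^W[\eps(v)]+S_K^B[if,-if].
\]
By \eqref{bg},
\begin{equation}\label{hom}
\dt S_K+i[\omega,S_K]=Y_K+S_K'.
\end{equation}

To treat $\mathcal D$, we split the product of $\nb h$ with a scalar function $w$ as
\begin{equation}\label{para}
w\nb h=w\,\pi_{K_2}\nb h+\mathcal Mw+\sum_{K>16K_2}a_K(0)P_Kw,
\end{equation}
where
\begin{align*}
\mathcal Mw&=\sum_K\big((1-\pi_{\max(K_2,K/16)})\nb h\big)P_Kw,\\
a_K(s)&=\tfrac12(\pi_{K/16}-\pi_{K_2})\RR\big(e^{is\Delta}\psi^++e^{-is\Delta}\psi^-\big).
\end{align*}
The pointwise bound $|a_K|^2\les\ld^2$ will be too large by one logarithm. For $K>16K_2$, we therefore introduce the time averages
\[
\mathcal V_K^\pm=\frac1{\tau_K}\int_0^{\tau_K}P_Ke^{\mp is\Delta}|a_K(s)|^2e^{\pm is\Delta}P_K\,ds,\qquad\tau_K=\ld^{-3}K^{-1}.
\]
All these objects are functions of a single state $u\in E_N$.

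\begin{proposition}\label{PROP:op}
Outside a $\mu_N$-negligible set, the following bounds hold for all $n$, $K$, $R\ge1$ and $s\in\R$:
\begin{gather}
|n|^2|\ft h(n)|+|\ft p(n)|+|\ft e(n)|+|\ft v(n)|+|\ft q_N(n)|\les\ld,\label{G1}\\
\|e^{is\Delta}\pi_R\RR\psi^\pm\|_{L^\infty}\les\ld,\qquad\|e^{is\Delta}\pi_R\RR f\|_{L^\infty}\les R\ld^{\frac32},\label{G2}\\
\sq{K^{-1}W_K^0}+\sq{K^{-1}Y_K}+\sq{KS_K}\les\ld^{\frac12},\label{G3}\\
\sq{B_K^0}+\sq{S_K'}\les\ld,\label{G4}\\
\|\mathcal M\|\les\ld^{\frac12},\qquad\|\mathcal V_K^\pm\|\les\ld.\label{G5}
\end{gather}
\end{proposition}

\begin{proof}
We discard negligible sets as we go.

\smallskip\noindent
$\bullet$ \textbf{Step 1: pointwise bounds.}
The bound \eqref{G1} follows from \eqref{hyp}, \eqref{xi} and \eqref{qvar}. The functions in \eqref{G2} are trigonometric polynomials in $(s,x)$ of degree at most $N^2$, so it suffices to bound them at $N^C$ points. The first is Gaussian with variance $O(\ld)$, which gives the first bound. In particular, $\|\nb h\|_{L^\infty}\les\ld$.

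Write $f=f_1+f_2$ according to $\sigma=\CC\xi+\CC\Pi^\perp q_N$. Given $h$, the field $f_1$ is centered Gaussian, and its covariance operator is at most $C\|\nb h\|_{L^\infty}^2\mathrm{Id}\les\ld^2\mathrm{Id}$. By Lemma \ref{LEM:Gibbs}, $\|f_2\|\les\ld^{3/2}$. The second bound in \eqref{G2} follows from the Gaussian tail for $f_1$ and from the Cauchy--Schwarz inequality for $f_2$.

\smallskip\noindent
$\bullet$ \textbf{Step 2: operators built from $W$.}
The entries of $K^{-1}W_K^0$, $K^{-1}W_K$ and $KS_K^W[e]$ are $O(K^{-1})\ft e(n-m)$, and $e=\xi-\Pi q_N$. Lemma \ref{LEM:sq} applies to the contribution of $\xi$. For the contribution of $\Pi q_N$, we use Lemma \ref{LEM:quad} with
\[
\sum_{|l_1+l_2|\le2K}|l_1|^{-2}|l_2|^{-2}\les(\log K)^2.
\]
This bounds its norm at scale $K$ by $C\ld K^{-1}\log K$, and the sum over $K>K_0$ is $O(\ld^{1/2})$. The entries of $S_K^W[\eps(v)]$ are $O(K^{-1})\ft v(n-m)$, so $\sq{S_K^W[\eps(v)]}\les\ld^{1/2}$.

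\smallskip\noindent
$\bullet$ \textbf{Step 3: operators built from $B$.}
Let $K>K_1$ and $K/2<\max(|j|,|k|)\le K$. Recall that $l=\pm(j-k)$, and put
\[
\theta=\frac{\ld K}{\ld K+\big||j|^2-|l|^2\big|},\qquad b^2=\frac{|k|\,\theta^2}{\ld|l|^2}.
\]
We claim that $b$ is admissible. An annulus of radius $O(K)$ and area $O(\ld K)$ contains $O(\ld K)$ lattice points. Also, $|j|^2-|l|^2=2j\cdot k-|k|^2$ is affine in $j$, with slope at least $|k|$ in one coordinate direction. Hence
\begin{equation}\label{count}
\sum_k\theta^2\les\ld K\quad\text{for fixed $j$ or fixed $l$},\qquad
\sum_j\theta^2\les\frac{\ld K^2}{|k|}\quad\text{for fixed $k$}.
\end{equation}
If $|l|>K/8$, then $b^2\les|k|\theta^2/(\ld K^2)$, and \eqref{count} gives \eqref{ad1} for this region. If $|l|\le K/8$, then $|j|>3K/8$ and $\theta\les\ld/K$. This region contributes $O(\ld K^{-1}\log K)=O(1)$ to \eqref{ad1}.

In \eqref{ad2} we always have $|l|>3K/8$. If the small frequency is $k$, the first bound in \eqref{count} gives $O(L/K)$. If the small frequency is $j$, then $\theta\les\ld/K$, and the sum is $O(\ld L^2K^{-3})=O(L/K)$. This proves the claim.

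Since $|\Omega|\ge||j|^2-|l|^2|$, we have
\[
\mathbf 1_{|\Omega|\le\ld K}+\frac{\ld K}{|\Omega|}\mathbf 1_{|\Omega|>\ld K}\les\theta.
\]
In terms of the white families $|l|\ft\psi^\pm(l)$, the coefficients of $B_K^0$ and of $\ld KS_K^B[\psi^+,\psi^-]$ are therefore $O(\ld^{1/2}b)$. Lemma \ref{LEM:sq} gives
\[
\sq{B_K^0}\les\ld,\qquad\sq{KS_K^B[\psi^+,\psi^-]}\les1.
\]
The coefficients of $K^{-1}B_K$ are $O(K^{-1/2}|l|^{-1})$, which is admissible as well. Together with Step 2, this proves \eqref{G3}.

The coefficient of $\ft f(l)$ in $S_K^B[if,-if]$ is
\[
O\big(|k|^{\frac12}\theta/(\ld K)\big)=O(\ld^{-\frac12}b).
\]
If $f$ were white noise, Lemma \ref{LEM:sq} would bound this family by $O(1)$. Anderson's inequality \cite{And} states that the tail of a seminorm of a centered Gaussian vector increases with the covariance. Conditioning on $h$ and using Step 1, we obtain $\sq{S_K^B[if_1,-if_1]}\les\ld$.

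For $f_2$ we use Hilbert--Schmidt norms. Fix $l$ and sum $|k|\theta^2/(\ld K)^2$ over $k$. By \eqref{count}, each of the $O(1)$ scales with $|l|/2\le K<8|l|$ contributes $O(\ld^{-1})$. Each scale $K\ge8|l|$ contributes $O(K^{-1})$, and $K>K_1$. Hence
\[
\sum_K\|S_K^B[if_2,-if_2]\|_{\mathrm{HS}}^2\les\ld^{-1}\|f_2\|^2\les\ld^2.
\]
This proves \eqref{G4}.

\smallskip\noindent
$\bullet$ \textbf{Step 4: the operators $\mathcal M$ and $\mathcal V_K^\pm$.}
On the support of $\mathcal M$ we have $|n-m|\gtrsim\max(|n|,|m|)$. Its part of scale $K$ thus has coefficients $O(K^{-1})$, and Lemma \ref{LEM:sq} and \eqref{sq1} apply.

The Gaussian mean of $|a_K(s,x)|^2$ is a constant of size $O(\ld)$. The fluctuation of $\mathcal V_K^\pm$ is a finite sum of matrices as in Lemma \ref{LEM:quad}, with coefficients bounded by
\[
\frac C{|l_1||l_2|\jb{\tau_K\Omega'}},\qquad\Omega'=\pm(|n|^2-|m|^2)\pm|l_1|^2\pm|l_2|^2.
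\]
Here $K/2<|n|,|m|\le K$ and $K_2<|l_1|,|l_2|\le K/16$. By symmetry, assume $|l_2|\le|l_1|\sim L$. Fix $l_2$ and one of the four quantities in Lemma \ref{LEM:quad}. Then exactly one of $n,m$ varies with $l_1$, so that
\[
\Omega'=\pm|c\pm l_1|^2\pm|l_1|^2+\text{const},\qquad|c|\ge7K/16.
\]
In the direction of the larger coordinate of $c$, the derivative of $\Omega'$ has a fixed sign and modulus at least $K/3$. Hence $\sum_{|l_1|\sim L}\jb{\tau_K\Omega'}^{-2}\les L\ld^3$. The sum of the squared coefficients is then
\[
\les\sum_{L\ge K_2}L^{-1}\ld^3\sum_{l_2}|l_2|^{-2}\les\ld^4/K_2\les1.
\]
Lemma \ref{LEM:quad} completes the proof of \eqref{G5}.
\end{proof}

\section{Proof of Theorem \ref{THM:lin}}\label{SEC:lin}

The lowest frequencies are controlled by
\[
\Theta_0(u)=\ld^{-1}\|\pi_{2K_0}e\|_{L^\infty}+\ld^{-\frac14}\|\pi_{K_2}\nb h\|_{L^\infty}.
\]
The next proposition is deterministic.

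\begin{proposition}\label{PROP:det}
Suppose that a solution of \eqref{VKN} satisfies \eqref{G1}--\eqref{G5} and $\Theta_0\le3$ on a time interval $I$. Then every solution of \eqref{lin} satisfies
\[
\|z(t)\|\les e^{C_*\ld|t-s|}\|z(s)\|,\qquad s,t\in I,
\]
with $C_*$ independent of $N$.
\end{proposition}

\begin{proof}
$\bullet$ \textbf{Step 1: the normal form.}
Define $\Gamma_{K_0}=1$ and $\Gamma_K=(1+S_K)\Gamma_{K/2}$, and let $\Gamma$ be the full product. By \eqref{G3}, $\|S_K\|\les\ld^{1/2}K^{-1}$, and the sum of these bounds over $K>K_0$ is small. All the products are therefore invertible, and
\begin{equation}\label{Gam}
\|\Gamma^{\pm1}-\Gamma_K^{\pm1}\|\les\ld^{\frac12}K^{-1},\qquad K\ge K_0.
\end{equation}
Set $\wt z=\Gamma^{-1}z$ and $z_K=\Gamma_K\wt z$, so that $\|\wt z\|\sim\|z\|$. Let $W^0=\sum_KW_K^0$ and $G_K=\mathcal A+W^0+\sum_{K_0<L<K}Y_L$.

Suppose that
\[
\dt z_K=(-i\omega+G_K+Y_K)z_K+F_K.
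\]
By \eqref{lin} and \eqref{dec}, this holds at the top scale with
\[
F_K=\Big(\pi_{K_0}W\pi_{K_0}+\pi_{K_1}B\pi_{K_1}+\sum_LB_L^0+\mathcal D\Big)z.
\]
Substituting $z_K=(1+S_K)z_{K/2}$ and using \eqref{hom}, we obtain
\[
\dt z_{K/2}=(-i\omega+G_K)z_{K/2}+(1+S_K)^{-1}\big(F_K+\mathcal R_Kz_{K/2}\big),
\]
where
\[
\mathcal R_K=[G_K,S_K]+Y_KS_K-S_K'.
\]
Descending through all the scales, we arrive at
\begin{equation}\label{lin2}
\dt\wt z=(-i\omega+\mathcal A+W^0)\wt z+\Gamma^{-1}\mathcal Dz+\mathcal R\wt z,
\end{equation}
with
\[
\mathcal R=\Gamma^{-1}\Big(\pi_{K_0}W\pi_{K_0}+\pi_{K_1}B\pi_{K_1}+\sum_KB_K^0\Big)\Gamma+\sum_K\Gamma_K^{-1}\mathcal R_K\Gamma_{K/2}.
\]

We claim that $\|\mathcal R\|\les\ld$. Since $\Theta_0\le3$,
\[
\|\pi_{K_0}W\pi_{K_0}\|\les\|\pi_{2K_0}e\|_{L^\infty}\les\ld,\qquad
\|\pi_{K_1}B\pi_{K_1}\|\les K_1^{\frac12}\|\pi_{K_2}\nb h\|_{L^\infty}\les\ld.
\]
Also, $\|\sum_KB_K^0\|\les\ld$ by \eqref{sq1} and \eqref{G4}.

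Since $S_K=\pi_KS_K\pi_K$, property \eqref{skew} allows us to replace $G_K$ in the commutator by
\[
G_K^\flat=\pi_K\mathcal A+\sum_{L\le2K}W_L^0+\sum_{L<K}Y_L.
\]
This is the reason for removing the highest scales first. By \eqref{G3} and a geometric sum in $L/K$, we have $\sq{K^{-1}G_K^\flat}\les\ld^{1/2}$. Then \eqref{sq1}, \eqref{G3} and \eqref{G4} give
\[
\Big\|\sum_K\mathcal R_K\Big\|+\sup_K\|\mathcal R_K\|\les\ld.
\]
By \eqref{Gam}, replacing $\Gamma_K^{-1}$ and $\Gamma_{K/2}$ by $\Gamma^{-1}$ and $\Gamma$ in the definition of $\mathcal R$ causes an error $O(\ld^{3/2}/K_0)$. This proves the claim.

The first operator in \eqref{lin2} is skew-adjoint. With $z'=(\Gamma^{-1})^*\wt z$, we conclude that
\begin{equation}\label{en1}
\Big|\frac d{dt}\|\wt z\|^2\Big|\les\ld\|\wt z\|^2+|\jb{\mathcal Dz,z'}|.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 2: reduction of the cubic term.}
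For $K>16K_2$, define
\[
Q_K(s,z)=\sum_\pm\int|a_K(s)|^2\,|e^{\pm is\Delta}P_K\RR w^\pm|^2\,dx,\qquad Q(z)=\sum_KQ_K(0,z).
\]
By \eqref{para}, \eqref{G5} and $\Theta_0\le3$,
\[
\sum_\pm\int|\nb h|^2|\RR w^\pm|^2\,dx\les\ld\|z\|^2+Q(z).
\]
Here we used that the terms of the last sum in \eqref{para} have frequencies $\sim K$, so that they are almost orthogonal. Since $c_N\les\ld$, the Cauchy--Schwarz inequality gives
\[
|\jb{\mathcal Dz,z'}|\les\ld\|\wt z\|^2+Q(z)+Q(z').
\]
By \eqref{G2}, $Q(y)\les\ld^2\|(1-\pi_{K_2})y\|^2$ for every $y$. The operators $\Gamma_{K_2}$ and $(\Gamma_{K_2}^{-1})^*$ do not change the frequencies above $K_2$. Thus \eqref{Gam} yields $Q(z-\wt z)+Q(z'-\wt z)\les\|\wt z\|^2$, and \eqref{en1} becomes
\begin{equation}\label{en2}
\Big|\frac d{dt}\|\wt z\|^2\Big|\le C_1\big(\ld\|\wt z\|^2+Q(\wt z)\big).
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 3: the modified energy.}
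Let
\[
\mathcal B=\sum_{K>16K_2}\int_0^{\tau_K}\Big(1-\frac s{\tau_K}\Big)Q_K(s,\wt z)\,ds.
\]
Then $0\le\mathcal B\les\ld^{-5}\|\wt z\|^2$. From \eqref{G2} we have $\|\mathcal D\|\les\ld^2$. Hence \eqref{lin2}, \eqref{skew} and \eqref{G3} give
\[
\|P_K(\dt\mp i\Delta)\wt w^\pm\|\les K\ld^{\frac12}\|\wt z\|,\qquad K>16K_2.
\]
By \eqref{bg} and \eqref{G2}, we also have $\|a_K(s)\|_{L^\infty}\les\ld$ and $\|(\dt-\partial_s)a_K(s)\|_{L^\infty}\les K\ld^{3/2}$. Therefore
\[
\Big|\Big(\frac d{dt}-\partial_s\Big)Q_K(s,\wt z)\Big|\les K\ld^{\frac52}\|\wt z\|^2.
\]
We integrate by parts in $s$ and use $\sum_K\tau_KK\ld^{5/2}\les\ld^{1/2}$. This gives
\[
\frac d{dt}\mathcal B=-Q(\wt z)+\sum_K\frac1{\tau_K}\int_0^{\tau_K}Q_K(s,\wt z)\,ds+O\big(\ld^{\frac12}\|\wt z\|^2\big).
\]
By the bound on $\mathcal V_K^\pm$ in \eqref{G5}, the $K$-th average is $O(\ld\|P_K\wt z\|^2)$. Hence
\[
\frac d{dt}\mathcal B=-Q(\wt z)+O(\ld\|\wt z\|^2).
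\]
The energies $\mathcal E_\pm=\|\wt z\|^2\pm C_1\mathcal B$ are comparable to $\|z\|^2$, and by \eqref{en2} they satisfy $\pm\frac d{dt}\mathcal E_\pm\les\ld\mathcal E_\pm$. We apply Gronwall's inequality to $\mathcal E_+$ forward in time and to $\mathcal E_-$ backward in time.
\end{proof}

We now use the invariance of $\mu_N$ to verify the hypotheses along trajectories. Note first that, by \eqref{VKN}, the bounds \eqref{G1} and \eqref{G2} imply
\begin{equation}\label{coef}
|\ft u(n)|\les\ld,\qquad|\dt\ft u(n)|\les\ld^2|n|^2,\qquad\|u\|_Z\le N,\qquad\|(1-\pi_R)u\|_\HH\les\ld R^{-\kappa}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{THM:lin}]
Let $\mathcal G\subset E_N$ be the set on which the bounds of Proposition \ref{PROP:op} hold. On the ball $\|u\|_Z\le2N$, the left-hand sides of \eqref{G1}--\eqref{G5} are $N^C$-Lipschitz. Indeed, they are norms of polynomials of degree at most three with coefficients bounded by a fixed power of $N$. Put
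\[
\Theta_1(u)=N^{C_2}\operatorname{dist}_Z(u,\mathcal G),
\]
with $C_2$ large and independent of $A$. Then \eqref{G1}--\eqref{G5} hold on $\{\Theta_1\le3\}$ with doubled constants.

On the same ball, the vector field of \eqref{VKN} is $O(N^C)$. By invariance and a union bound over a grid of $N^C$ times, the set
\[
\mathcal N=\Big\{u:\sup_{|t|\le2}\Theta_1(\Phi_t^Nu)>\tfrac12\Big\}
\]
is negligible.

At each point, $\pi_{2K_0}e$ and $\pi_{K_2}\nb h$ have $L^2(\gamma_N)$-norms $O(\ld^{9/10})$ and $O((\log\ld)^{1/2})$. Their suprema are controlled by $\ld^C$ points, so \eqref{hyp} gives $\mu_N(\Theta_0>\frac12)=O(\ld^{-\infty})$. For $u\notin\mathcal N$, the function $t\mapsto\Theta_0(\Phi_t^Nu)$ is $\ld^C$-Lipschitz on $[-2,2]$ by \eqref{coef}. A union bound over $\ld^C$ times shows that $\Theta=\max(\Theta_0,\Theta_1)$ satisfies
\begin{equation}\label{good}
\mu_N\Big(\sup_{|t|\le1}\Theta(\Phi_t^Nu)>1\Big)=O(\ld^{-\infty}).
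\end{equation}
The theorem now follows from Proposition \ref{PROP:det}.
\end{proof}

\section{Proof of Theorem \ref{THM:comp}}\label{SEC:comp}

Let $\delta=\frac1{100}$, and fix $T\in(0,1]$ with $2C_*T\le\delta$. We denote by $|dF|$ the norm of a differential in the dual of $Z$. The Poisson bracket, for which $(h,p)$ and $(U,v)$ are conjugate pairs, satisfies
\[
|\{F,G\}|\les|dF|\,|dG|
\]
uniformly in $N$. Let $\mathcal L_NF=\{F,H_N\}$. We write $F\prec y$ if $|F|\le N^C$ almost everywhere and $|F|\les y$ outside a negligible set.

\subsection{A Lipschitz cutoff}

\begin{lemma}\label{LEM:cut}
There is a compactly supported Lipschitz function $\chi_N:E_N\to[0,1]$ with the following properties.

\smallskip\noindent
\textup{(i)} $\mu_N(\chi_N\ne1)=O(\ld^{-\infty})$.

\smallskip\noindent
\textup{(ii)} If $u\in\supp\chi_N$ and $|s|,|t|\le T$, then $\Phi_s^Nu$ satisfies \eqref{G2} and \eqref{coef}, and
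\[
\|D\Phi_{t-s}^N(\Phi_s^Nu)\|_{Z\to Z}\les N^\delta.
\]

\noindent
\textup{(iii)} $|d\chi_N|+|\mathcal L_N\chi_N|\prec N^{2\delta}$.
\end{lemma}

\begin{proof}
Let $\rho:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\chi_N(u)=\rho\Big(\sup_{|t|\le T}\Theta(\Phi_t^Nu)\Big).
\]
Then (i) follows from \eqref{good}. Proposition \ref{PROP:det} applies in a neighborhood of $\supp\chi_N$. This gives (ii) and the bound $N^C$ in (iii).

Near a point outside $\mathcal N$, we may replace $\Theta$ by $\Theta_0$ in the definition of $\chi_N$. The function $\Theta_0$ is $\ld^C$-Lipschitz on $Z$, and it is $\ld^C$-Lipschitz in time along the trajectory of such a point. Thus $|d\chi_N|\les\ld^CN^\delta$ and $|\mathcal L_N\chi_N|\les\ld^C$ outside $\mathcal N$.
\end{proof}

\subsection{A change of variables}

Let $N\le M\le2N$. Formula \eqref{Ham} also defines $H_N$ on $E_M$. Its flow there is the product of $\Phi^N_t$ with a linear flow on the extra modes, and its Gibbs measure is the product of $\mu_N$ with a Gaussian measure. We keep the notation $\Phi^N_t$ and $\mu_N$ for these extensions.

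Let $\TT:E_M\to E_M$ fix $h,p,v$ and act on $e=\eps(U)$ by
\[
e\longmapsto e+(1-\pi_{\sqrt N})\Pi(q_M-q_N).
\]
We define $\mathcal P_{N,M}$ as $\TT$ followed by the projection onto $E_N$. The map $\TT$ preserves volume. At every point satisfying \eqref{G2},
\begin{equation}\label{DT}
\|(D\TT)^{\pm1}-1\|_{Z\to Z}\les N^{-\frac14}\big(\|\nb h\|_{L^\infty}+\|\pi_N\nb h\|_{L^\infty}\big)\les\ld N^{-\frac14},
\end{equation}
because $Z$ measures $e$ in $\dot H^{-1/2}$.

We abbreviate $(\Phi_t^M,\mu_M,\mathcal L_M)$ by $(\Psi_t,\mathfrak m,\mathcal L)$. Let $\wt\Psi_t$, $\wt{\mathfrak m}$, $\wt{\mathcal L}$ and $\{\cdot,\cdot\}^\sim$ be the pull-backs under $\TT$ of $\Phi_t^N$, $\mu_N$, $\mathcal L_N$ and the Poisson bracket.

\begin{lemma}\label{LEM:meas}
For every bounded function $F$ on $E_M$,
\[
\Big|\int F\,d\mathfrak m-\int F\,d\wt{\mathfrak m}\Big|\les N^{-\frac14}\int|F|\,d\mathfrak m+N^{-A}\|F\|_{L^\infty}.
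\]
In particular, $\mathfrak m$ and $\wt{\mathfrak m}$ have the same negligible sets, and their total variation distance is $O(N^{-1/4})$.
\end{lemma}

\begin{proof}
Let $\xi=e+\Pi q_M$ and $\eta=\pi_{\sqrt N}\Pi(q_M-q_N)$. Then $(e+\Pi q_N)\circ\TT=\xi-\eta$. Hence $d\wt{\mathfrak m}=\zeta e^{-r}d\mathfrak m$, where $\zeta$ is a constant and
\[
r=-\jb{\CC\xi,\eta}+\tfrac12\jb{\CC\eta,\eta}+V_N^\circ-V_M^\circ.
\]
By \eqref{qvar}, the Gaussian mean of $\|\eta\|^2$ is $O(\ld/N)$. Under $\mathfrak m$, the field $\xi$ is white and independent of $h$. Under $\wt{\mathfrak m}$, the same is true of $\xi-\eta$. By \eqref{Vvar}, for either reference Gaussian measure, $r$ is a polynomial of degree four with $L^2$-norm $O(\ld N^{-1/2})$. By \eqref{hyp} and Lemma \ref{LEM:Gibbs}, the set $\{|r|>N^{-1/4}\}$ has measure $O(N^{-A})$ for both $\mathfrak m$ and $\wt{\mathfrak m}$. Integrating over its complement gives $\zeta=1+O(N^{-1/4})$, and the lemma follows.
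\end{proof}

\subsection{The duality argument}

Fix $a'>0$. Let $\mathfrak c(u)$ be the real or imaginary part of a component of $\ft u(n)$, where $|n|\le\ld^{a'}$. For large $N$ we have $\mathfrak c\circ\TT=\mathfrak c$. Fix $|t|\le T$ and define
\[
F=(\mathfrak c\,\chi_N)\circ\TT,\qquad G=\chi_M\cdot\big(F\circ\Psi_t-F\circ\wt\Psi_t\big).
\]
For $s$ between $0$ and $t$, set $F_s=F\circ\wt\Psi_{t-s}$ and $G_s=G\circ\Psi_{-s}$. Both are $O(\ld)$.

By \eqref{coef} and Lemma \ref{LEM:cut},
\[
|d(\mathfrak c\chi_N)|+|\mathcal L_N(\mathfrak c\chi_N)|\prec N^{3\delta}.
\]
Each flow preserves its own measure, so by Lemma \ref{LEM:meas} both flows preserve the class of negligible sets. On the set $\bigcup_{|s|\le T}\Psi_s(\supp\chi_M)$, the bound \eqref{DT} holds. The chain rule and Lemma \ref{LEM:cut}\,(ii) therefore give, on this set,
\begin{equation}\label{grad}
|dF|+|\wt{\mathcal L}F_s|\prec N^{3\delta},\qquad|dF_s|+|dG|\prec N^{4\delta},\qquad|dG_s|\prec N^{5\delta}.
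\end{equation}
Note that a flow is differentiated here only along trajectories that meet the support of its own cutoff.

Differentiating $\int G\,(F_s\circ\Psi_s)\,d\mathfrak m$ in $s$ and using the invariance of $\mathfrak m$, we get
\[
\int\chi_M\big(F\circ\Psi_t-F\circ\wt\Psi_t\big)^2d\mathfrak m=\int_0^t\int G_s\,(\mathcal L-\wt{\mathcal L})F_s\,d\mathfrak m\,ds.
\]
By \eqref{KMS} for each of the two systems, the inner integral equals
\[
\int\big(\{F_s,G_s\}-\{F_s,G_s\}^\sim\big)\,d\mathfrak m+\int\big(\{F_s,G_s\}^\sim-G_s\wt{\mathcal L}F_s\big)\,d(\mathfrak m-\wt{\mathfrak m}).
\]
These identities involve only first derivatives, and $G$ has compact support. They thus extend from smooth to Lipschitz functions by mollification.

By \eqref{DT}, the first integrand is $O(\ld N^{-1/4}|dF_s||dG_s|)$. The second integral is estimated by Lemma \ref{LEM:meas}. We take $A$ large enough to absorb the powers $N^C$ on the negligible sets. Then \eqref{grad} yields
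\[
\int\chi_M\big(F\circ\Psi_t-F\circ\wt\Psi_t\big)^2d\mathfrak m\les\ld N^{-\frac14+9\delta}\les N^{-\frac18}.
\]
By invariance and Lemmas \ref{LEM:cut} and \ref{LEM:meas}, the three cutoffs in this integral equal $1$ outside a set of measure $O(\ld^{-\infty})$. Chebyshev's inequality gives
\[
\mathfrak m\Big(\big|\mathfrak c(\Phi_t^Mu)-\mathfrak c(\Phi_t^N\mathcal P_{N,M}u)\big|>N^{-\frac1{32}}\Big)=O(\ld^{-\infty}).
\]

We take a union bound over all such $\mathfrak c$ and over a grid of times whose spacing is a large negative power of $\ld$. Where $\chi_M(u)=\chi_N(\TT u)=1$, both trajectories satisfy \eqref{coef} on $[-T,T]$. This controls the times between grid points. It also shows that the frequencies above $\ld^{a'}$ contribute $O(\ld^{1-\kappa a'})$ to the $\HH$-norm. Since $a'$ is arbitrary, Theorem \ref{THM:comp} follows. \qed

\section{On the limiting equation}\label{SEC:eq}

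It remains to prove Theorem \ref{THM:main}\,(iii). The only delicate term is $\sigma\nb h$, whose Fourier coefficients have variance of order $\log N$ at a fixed time. The next lemma shows that the high frequencies contribute essentially a time derivative.

\begin{lemma}\label{LEM:prod}
Let $\varphi$ be a real vector-valued trigonometric polynomial, and let $\phi\in C_c^\infty(\R)$. If $R\le N$ is large, then the solution of \eqref{VKN} with initial law $\mu_N$ satisfies
\[
\Big\|\int\phi(t)\jb{\varphi,\sigma\nb(1-\pi_R)h}\,dt\Big\|_{L^2(\mu_N)}\les_{\varphi,\phi}\ld^3R^{-1}.
\]
\end{lemma}

\begin{proof}
Write $h^>=(1-\pi_R)h$ and $p^>=(1-\pi_R)p$, and let
\[
G=\jb{\varphi,(\CC e)\nb\Delta^{-2}p^>},\qquad\mathcal K=\nb\Delta^{-2}(\pi_N-\pi_R)\Div.
\]
In this proof, $O(\cdot)$ refers to the norm of $L^2(\mu_N)$. We have $G=O(R^{-2})$, and by \eqref{VKN}
\begin{equation}\label{LG}
\begin{split}
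\mathcal L_NG+\jb{\varphi,\sigma\nb h^>}
&=\jb{\varphi,(\CC\eps(v))\nb\Delta^{-2}p^>}+\jb{\varphi,(\CC q_N)\nb h^>}\\
&\quad+\jb{\varphi,(\CC e)\mathcal K(\sigma\nb h)}.
\end{split}
\end{equation}
The first term on the right is $O(R^{-1})$. By \eqref{qvar}, the third chaos component of the second term is $O(\ld R^{-1})$. Its remaining component is linear in $h$.

In the last term, we insert \eqref{xi} and condition on $h$. We have $\|\mathcal K\|\les R^{-2}$ and $\|\mathcal K\|_{\mathrm{HS}}\les R^{-1}$, and all $L^r(\mu_N)$-norms of $\|q_N\|+\|\nb h\|_{L^\infty}$ are $\les\ld$. The part quadratic in $\xi$ thus differs by $O(\ld R^{-1})$ from its conditional mean, which is linear in $h$. The other parts are $O(\ld^3R^{-2})$.

Hence the right-hand side of \eqref{LG} equals $\Lambda(h)+O(\ld^3R^{-1})$ for a deterministic linear form $\Lambda$. By translation invariance, $\Lambda$ involves only the frequencies of $\varphi$.

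To see that $\Lambda$ is small, we multiply \eqref{LG} by $\Lambda(h)$ and integrate. By invariance,
\[
\int\Lambda(h)\,\mathcal L_NG\,d\mu_N=-\int\Lambda(p)\,G\,d\mu_N=0,
\]
since the integrand on the right is odd in $p^>$. In $\jb{\varphi,\sigma\nb h^>}$, the part containing $\xi$ is orthogonal to $\Lambda(h)$. The other part is $\jb{\varphi,(\CC\Pi^\perp q_N)\nb h^>}$. By \eqref{null}, its third chaos component has variance $\les\sum_{|n|>R}|n|^{-4}$, and its first chaos component has coefficients $\les\sum_{|n|>R}|n|^{-3}$. It is therefore $O(R^{-1})$.

It follows that $\Lambda(h)=O(\ld^3R^{-1})$, and so $\jb{\varphi,\sigma\nb h^>}=-\mathcal L_NG+O(\ld^3R^{-1})$. Stationarity and an integration by parts in time complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(iii)}]
By stationarity and a partition of unity, we may assume that $\supp\phi\subset(-T,T)$. We use the coupling in \eqref{rate}, and mark quantities associated with $X_N$ by a superscript $N$.

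The equations $\dt h=p$ and $\dt U=v$ pass to the limit directly. By \eqref{qvar}, Lemma \ref{LEM:Gibbs} and stationarity,
\begin{equation}\label{qq}
\E\|q_N(h^N(t))-q_{R'}(h^N(t))\|_{H^{-2}}^2+\E\|q(h(t))-q_{R'}(h(t))\|_{H^{-2}}^2\les(R')^{-2}
\end{equation}
for $R'\le N$. Since $q_{R'}$ is continuous, we also obtain $\dt v=\Div\sigma$.

Let $\varphi=\nb\vartheta$ for a real trigonometric polynomial $\vartheta$. Given large $R$, choose a dyadic $N$ with $\ld\sim R^{1/4}$. By \eqref{VKN} and Lemma \ref{LEM:prod},
\[
\int\Big(\phi''\jb{\vartheta,h^N}+\phi\jb{\Delta^2\vartheta,h^N}+\phi\jb{\nb\vartheta,\sigma^N\nb\pi_Rh^N}\Big)\,dt\longrightarrow0
\]
in probability as $R\to\infty$. Take $R'=R^{10}$. By \eqref{qq}, we may replace $q_N$ by $q_{R'}$ in this expression, and $q$ by $q_{R'}$ in the corresponding expression for $X$, with errors tending to zero. The two expressions are then the same cubic polynomial, evaluated at $X_N$ and at $X$. On bounded subsets of $C([-T,T];\HH)$, its Lipschitz constant is at most a fixed power of $R$, and hence of $\ld$. By \eqref{rate}, the difference tends to zero in probability. This proves the equation for $p$.
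\end{proof}

\end{document}
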